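\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\db}{\overline{\partial}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Heat kernels on K\"ahler manifolds and the partial $C^{0}$ estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper gives a short proof of the partial $C^{0}$ estimate of Donaldson and
Sun \cite[Theorem 1.1]{DS}, a uniform lower bound for the Bergman function which
goes back to a conjecture of Tian \cite{Tian2}. The proof uses the heat equation
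on one manifold at a time, and no limit spaces appear in it. First we recall the
statement.

Let $(X,g,J)$ be a compact connected K\"ahler manifold of complex dimension $n$,
with K\"ahler form $\omega=g(J\cdot,\cdot)$. Let $L\to X$ be a Hermitian line
bundle with a unitary connection of curvature $-i\omega$. The letter $X$ will
stand for all of this structure. For $k\geq 1$ the Bergman function is
$$\rho_{k,X}(x)=\max\{\,|s(x)|^{2}: s\in H^{0}(X,L^{k}),\ \|s\|_{L^{2}}\leq 1\,\},$$
or equivalently $\sum|s_{\alpha}(x)|^{2}$ for an orthonormal basis $(s_\alpha)$
of $H^{0}(X,L^{k})$. The class $\cK(n,c,V)$ of \cite{DS} consists of those $X$
of volume $V$ with $-g/2\leq\Ric\leq g$ in which every ball of radius
$r<{\rm diam}\,X$ has volume at least $c\pi^{n}r^{2n}/n!$. We work in the class
$\cN(n,v)$, for $v>0$, defined by the two conditions
\begin{equation}\label{hyp}
\Ric\geq -g,\qquad \Vol\,B(x,1)\geq v\quad\text{for all }x\in X.
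\end{equation}
Considering separately the cases ${\rm diam}\,X>1$ and ${\rm diam}\,X\leq1$, we
see that $\cK(n,c,V)\subset\cN(n,v)$ for $v=\min(c\pi^{n}/n!,V)$.

\begin{thm}\label{main}
There are an integer $k_{0}\geq1$ and a number $b>0$, depending only on $n$ and
$v$, such that $\rho_{k_{0},X}(x)\geq b^{2}$ for every $X$ in $\cN(n,v)$ and
every $x\in X$. In particular such a bound holds on $\cK(n,c,V)$, with constants
depending only on $n,c,V$.
\end{thm}

The statement is not new. Tian \cite{Tian1} treated K\"ahler-Einstein del Pezzo
surfaces, Donaldson and Sun treated $\cK(n,c,V)$, and Liu and Sz\'ekelyhidi
\cite{LS} removed the upper bound on the Ricci curvature; see also
\cite{Zhang,Zhou}. As far as we know, all earlier proofs in general dimension
rest on a structure theory for singular limit spaces. In \cite{DS} one needs to
know that tangent cones are metric cones, that their singular sets have
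codimension greater than two, and that the convergence is $C^{1,\alpha}$
elsewhere. One then cuts off a Gaussian section near the singular set, corrects
its holonomy and transplants it to the manifold. The proof in \cite{LS} uses in
addition Perelman's pseudolocality theorem. Here, apart from textbook
differential geometry, the only result we import is the Gaussian heat kernel
estimate of Li and Yau \cite{LY}.

Our candidate for a peak section at $x$ is the heat kernel $u$ of $L^{k}$ based
at $x$. On ${\mathbb C}^{n}$ it satisfies a first order equation $\beta=0$,
which forces $\db u$ to be small compared with $u$ once $kt$ is large. On a
general manifold $\beta$ obeys a heat equation whose source is controlled by the
derivative of an entropy. The entropy is bounded, so $\beta$ is small at some
time $t$ in a definite range. It remains to choose $k$, comparable to $1/t$, so
that $u$ itself is not small. The heat kernels of the powers $L^{k}$ are the
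Fourier coefficients of the scalar heat kernel of the unit circle bundle, and
the Li-Yau lower bound on that manifold shows that they cannot all be small.

Several of these ideas are borrowed. The plan of finding an almost conical
scale, adjusting the power of $L$, projecting to the holomorphic sections and
finally taking a common multiple is that of \cite{DS}, which builds on Tian's
peak sections. The entropy formula is Ni's version \cite{Ni} of Perelman's
\cite{Per}; it is used to detect conical scales in \cite{CJN} and, for the Ricci
flow, in \cite{Bam}. On a fixed manifold, the passage from the heat kernel to
the Bergman kernel through the spectral gap appears in \cite{DLM}, and the
Fourier expansion on the circle bundle in \cite{MMZ}. Our use of the latter is
modelled on Li's bound for the order of a fundamental group by the heat kernel
of the universal cover \cite{Li}. The form $\beta$ is a magnetic version of the
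classical operator $2t\nabla+y$, which commutes with the Euclidean heat
operator. What we believe to be new is the identity in Lemma \ref{identity} and
the resulting proof, through Propositions \ref{peak} and \ref{power}.

Section 2 collects the background and Section 3 contains the proof. We do not
revisit the applications to Gromov-Hausdorff limits which are derived from the
estimate in \cite{DS}.

\section{Background}

From now on $X$ is in $\cN(n,v)$ and $x$ is a fixed point of $X$. The letter $C$
denotes a positive constant depending only on $n$ and $v$, which may change from
line to line. We write $\Delta=-\nabla^{*}\nabla$, on functions and on sections
of bundles, and $\|\cdot\|_{p}$ for the $L^{p}$ norm.

\subsection{The scalar heat kernel}

We use the Li-Yau estimate in the following form (\cite{LY}; see also
\cite[Chapter 5]{SC}). For each $m$ there is a constant $C_{m}$ such that if $M$
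is a compact connected Riemannian $m$-manifold, $t>0$ and $\Ric\geq -g/t$, then
the heat kernel of $M$ satisfies
\begin{equation}\label{LY}
\frac{e^{-C_{m}d(y,z)^{2}/t}}{C_{m}\Vol\,B(y,\sqrt t)}\leq H_{t}(y,z)\leq
\frac{C_{m}\,e^{-d(y,z)^{2}/(C_{m}t)}}{\Vol\,B(y,\sqrt t)}.
\end{equation}
Under the same hypothesis Bishop's inequality bounds $\Vol\,B(y,\sqrt t)$ by a
dimensional multiple of $t^{m/2}$, so after enlarging $C_{m}$ we also have
\begin{equation}\label{diag}
H_{t}(y,y)\geq C_{m}^{-1}t^{-m/2}.
\end{equation}
On $X$ the Bishop-Gromov inequality gives $\Vol\,B(y,r)\leq Cr^{2n}e^{Cr}$ for
all $r$, and $\Vol\,B(y,r)\geq C^{-1}r^{2n}$ for $r\leq1$. So there is a
constant $A=A(n,v)\geq1$, fixed from now on, such that
\begin{equation}\label{gauss}
C^{-1}t^{-n}e^{-Cd(y,z)^{2}/t}\leq H_{t}(y,z)\leq
A\,t^{-n}e^{-d(y,z)^{2}/(Ct)}\qquad(0<t\leq1).
\end{equation}

Write $H=H_{t}(\cdot,x)=e^{-f}$, so that $\int H=1$ and
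$\partial_{t}f=\Delta f-|\nabla f|^{2}$. The tensor
$$E=\nabla^{2}f-\frac{g}{2t}$$
vanishes in Euclidean space, and more generally when $x$ is the vertex of a
cone. We put
$$I(t)=\int|\nabla f|^{2}H=\int(\Delta f)H,\qquad \eps(t)=t^{2}\int|E|^{2}H,$$
and
$$\delta(t)=\eps(t)+\frac1t\int_{0}^{t}\eps(s)\,ds.$$

\begin{lem}\label{entropy}
We have $tI(t)\leq C$ for $t\leq1$, and
$\int_{0}^{1}\delta(t)\,\frac{dt}{t}\leq C_{1}$ for a constant
$C_{1}=C_{1}(n,v)$.
\end{lem}

\begin{proof}
Let $S(t)=\int fH$, so that $S'=I$. By \eqref{gauss},
$$-C\leq f-n\log t\leq C+C\,d(x,\cdot)^{2}/t .$$
Summing the upper bound in \eqref{gauss} over annuli of width $\sqrt t$ gives
$\int d(x,\cdot)^{2}H\leq Ct$. Hence $|S-n\log t|\leq C$ on $(0,1]$. Bochner's
formula gives
$$(\partial_{t}-\Delta)(|\nabla f|^{2}H)
=-2\big(|\nabla^{2}f|^{2}+\Ric(\nabla f,\nabla f)\big)H,$$
and so $I'\leq-2\int|\nabla^{2}f|^{2}H+2I$. In particular $e^{-2t}I$ is
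non-increasing, which yields $tI(t)\leq2e\,(S(t)-S(t/2))\leq C$.

Thus the entropy $W=tI+S-n\log t$ is bounded on $(0,1]$. Since
$2t|E|^{2}=2t|\nabla^{2}f|^{2}-2\Delta f+n/t$, we have
$$W'=tI'+2I-\frac nt\leq-\frac{2\eps}{t}+2tI,$$
and therefore $\int_{0}^{1}\eps\,dt/t\leq C$. By Fubini's theorem
$\int_{0}^{1}\delta\,dt/t\leq2\int_{0}^{1}\eps\,dt/t$.
\end{proof}

\subsection{Complex differential geometry}

For a section $s$ of $L^{k}$ we have the orthogonal splitting
$\nabla s=\partial s+\db s$, and $-\Delta s=2\db^{*}\db s+nks$. So for $k\geq1$
the holomorphic sections form the $nk$-eigenspace of $-\Delta$. Let $\Pi$ be the
orthogonal projection to this space. By the Bochner-Kodaira-Nakano formula
\cite[Chapter VII]{Dem}, the $\db$-Laplacian on $\Omega^{0,1}(L^{k})$ is bounded
below by $k+\Ric\geq k-1$. Applied to $\db$ of the eigensections, this gives
H\"ormander's estimate
\begin{equation}\label{gap}
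\|\db s\|_{2}^{2}\geq(k-1)\big(\|s\|_{2}^{2}-\|\Pi s\|_{2}^{2}\big).
\end{equation}

On time-dependent $1$-forms, ordinary or with values in $L^{k}$, define
$$\cD=\partial_{t}-\Delta+\Ric .$$
This operator preserves types. Since the curvature $-ik\omega$ of $L^{k}$ is
parallel, the Ricci identity reads
$$(\Delta-\Ric)\nabla s=\nabla\Delta s+2ik\,(\nabla s)\circ J
=\nabla\Delta s-2k\,\partial s+2k\,\db s .$$
So if a section $u$ of $L^{k}$ solves $\partial_{t}u=\Delta u$, then
\begin{equation}\label{comm}
\cD\,\partial u=2k\,\partial u,\qquad\cD\,\db u=-2k\,\db u .
\end{equation}

Kato's inequality (see \cite{HSU}) says that, in the sense of distributions,
$(\partial_{t}-\Delta)|u|\leq0$ for such a solution $u$, and
$(\partial_{t}-\Delta)|\phi|\leq|\phi|+|\cD\phi|$ for any $L^{k}$-valued
$1$-form $\phi$. By the first inequality the heat kernel $K^{k}_{t}$ of $L^{k}$
satisfies $|K_{t}^{k}(y,z)|\leq H_{t}(y,z)$. By the second, for $0<s<t\leq1$,
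\begin{align}
\|\phi(t)\|_{1}&\leq e\Big(\|\phi(s)\|_{1}
+\int_{s}^{t}\|\cD\phi(r)\|_{1}\,dr\Big),\label{L1}\\
\|\phi(t)\|_{\infty}&\leq C(t-s)^{-n/2}\|\phi(s)\|_{2}
\qquad\text{if }\cD\phi=0.\label{Linf}
\end{align}
For \eqref{Linf} we use comparison with the scalar heat equation and the bound
$\|H_{t-s}(y,\cdot)\|_{2}^{2}\leq A(t-s)^{-n}$.

Finally, for any integer $k$, let $(s_{j})$ be an orthonormal basis of
eigensections of $-\Delta$ on $L^{k}$, with eigenvalues $\lambda_{j}\geq0$, and
put
$$Q_{k}(t)=K_{t}^{k}(x,x)=\sum_{j}e^{-\lambda_{j}t}|s_{j}(x)|^{2}.$$
Then $\log Q_{k}$ is a convex function of $t$, complex conjugation gives
$Q_{-k}=Q_{k}$, and $Q_{k}(t)\leq At^{-n}$ for $t\leq1$. For $k\geq1$ the
holomorphic sections contribute $e^{-nkt}\rho_{k,X}(x)$ to the sum. Taking
$t=1/k$, we find that at every point
\begin{equation}\label{upper}
\rho_{k,X}\leq Ae^{n}k^{n}.
\end{equation}

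\section{Proof of Theorem \ref{main}}

\subsection{Reduction to the local case}

As in \cite{DS}, it is enough to find a power of $L$ which depends on the point.

\begin{thm}\label{local}
There are an integer $k_{1}$ and a number $b_{1}>0$, depending only on $n$ and
$v$, such that for each $X$ in $\cN(n,v)$ and each $x\in X$ we have
$\rho_{k,X}(x)\geq b_{1}$ for some $k$ with $1\leq k\leq k_{1}$.
\end{thm}

To deduce Theorem \ref{main}, put $k_{0}=k_{1}!$ and $B=Ae^{n}k_{1}^{n}$. Given
$x$, choose $k\leq k_{1}$ and $s\in H^{0}(X,L^{k})$ with $\|s\|_{2}=1$ and
$|s(x)|^{2}\geq b_{1}$. By \eqref{upper}, $|s|^{2}\leq B$ everywhere; in
particular $b_{1}\leq B$. With $\mu=k_{0}/k$, the holomorphic section $s^{\mu}$
of $L^{k_{0}}$ has $\|s^{\mu}\|_{2}^{2}\leq B^{\mu-1}\leq B^{\mu}$. Hence
$\rho_{k_{0},X}(x)\geq(b_{1}/B)^{\mu}\geq(b_{1}/B)^{k_{0}}$.

\subsection{Proof of Theorem \ref{local}}

\subsubsection{The heat kernel as a peak section}

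We first bound the Bergman function below by the heat kernel, with an error
governed by $\delta$.

\begin{prop}\label{peak}
There is a constant $C_{2}=C_{2}(n,v)$ such that if $0<t\leq1/2$ and $kt\geq n$,
then
$$\rho_{k,X}(x)\geq\tfrac12\,Q_{k}(2t)-C_{2}\,e^{kt}\sqrt{\delta(t)}\;t^{-n}.$$
\end{prop}

Fix $k\geq1$ and a unit vector $\sigma$ in the fibre of $L^{k}$ at $x$. Let
$u=K^{k}_{t}(\cdot,x)\sigma$ and $w=u/H$. Then $\partial_{t}u=\Delta u$,
$|w|\leq1$ and
\begin{equation}\label{gradw}
H\nabla w=\nabla u+u\,df .
\end{equation}
Put $\xi=2t\,df$ and define an $L^{k}$-valued $1$-form by
$$\beta=\alpha_{+}\,\partial u+\alpha_{-}\,\db u+u\,\xi,\qquad
\alpha_{+}=\frac{1-e^{-2kt}}{k},\qquad\alpha_{-}=\frac{e^{2kt}-1}{k}.$$
The coefficients are suggested by ${\mathbb C}^{n}$, where $\xi=r\,dr$ and
Mehler's formula shows that $\beta=0$. In the next lemma $E$ acts on $1$-forms
as an endomorphism.

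\begin{lem}\label{identity}
$\cD\beta=-4t\,H\,E(\nabla w)$.
\end{lem}

\begin{proof}
We have $\alpha_{\pm}'\pm2k\alpha_{\pm}=2$, so \eqref{comm} gives
$$\cD(\alpha_{+}\partial u+\alpha_{-}\db u)=2\nabla u .$$
Differentiating $\partial_{t}f=\Delta f-|\nabla f|^{2}$ gives
$\cD\,df=-2\nabla^{2}f(df)=-2E(df)-df/t$. Hence
$$\cD\xi=-4t\,E(df),\qquad\nabla\xi=g+2tE .$$
By the product rule, in an orthonormal frame,
$$\cD(u\xi)=u\,\cD\xi-2\sum_{j}\nabla_{j}u\,\nabla_{j}\xi
=-2\nabla u-4t\,E(\nabla u+u\,df).$$
Adding the two results and using \eqref{gradw} proves the lemma.
\end{proof}

\begin{lem}\label{bounds}
For $0<t\leq1$ we have
$$\|\beta(t)\|_{1}\leq8\sqrt{t\,\delta(t)},\qquad
\|\nabla u(t)\|_{\infty}\leq Ce^{kt}\,t^{-n-1/2}.$$
\end{lem}

\begin{proof}
Let $G(t)=\int|\nabla w|^{2}H$. Since $u$ and $H$ both solve the heat equation,
$$(\partial_{t}-\Delta)(|w|^{2}H)=-2|\nabla w|^{2}H .$$
As $0\leq\int|w|^{2}H\leq1$, it follows that $\int_{0}^{1}G\,dt\leq1/2$. Lemma
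\ref{identity} and two applications of the Cauchy-Schwarz inequality give
$$\int_{0}^{t}\|\cD\beta\|_{1}\,ds\leq4\int_{0}^{t}\sqrt{\eps G}\,ds
\leq\sqrt{8\,t\,\delta(t)} .$$
At times $s\leq1/k$ we have $\alpha_{\pm}\leq7s$, so \eqref{gradw} gives
$|\beta|\leq9s\,(|\nabla w|+|\nabla f|)H$ and
$$\|\beta(s)\|_{1}\leq9s\big(\sqrt{G(s)}+\sqrt{I(s)}\big).$$
The right hand side tends to zero along some sequence $s\to0$, because $G$ is
integrable and $sI(s)\leq C$. The first estimate now follows from \eqref{L1},
since $e\sqrt8<8$.

By \eqref{comm}, the forms $e^{-2kt}\partial u$ and $e^{2kt}\db u$ lie in the
kernel of $\cD$. So \eqref{Linf} gives
$\|\nabla u(t)\|_{\infty}\leq Ce^{kt}t^{-n/2}\|\nabla u(t/2)\|_{2}$. Since
$\lambda e^{-\lambda t/2}\leq1/t$ for $\lambda\geq0$, we have
$$\|\nabla u(t/2)\|_{2}^{2}=\sum_{j}\lambda_{j}e^{-\lambda_{j}t}|s_{j}(x)|^{2}
\leq t^{-1}Q_{k}(t/2)\leq Ct^{-n-1},$$
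and this proves the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{peak}]
We pair $\beta$ with $\nabla u$ at time $t$. We have
${\rm Re}\,\langle u\xi,\nabla u\rangle=\frac12\langle\xi,d|u|^{2}\rangle$ and
${\rm div}\,\xi=2n+2t\,\tr E$, so integration by parts gives
$$\alpha_{+}\|\partial u\|_{2}^{2}+\alpha_{-}\|\db u\|_{2}^{2}
=n\|u\|_{2}^{2}+t\int|u|^{2}\,\tr E+{\rm Re}\int\langle\beta,\nabla u\rangle .$$
Since $|u|^{2}\leq H^{2}\leq At^{-n}H$, the second term on the right is at most
$At^{-n}\sqrt{2n\,\eps(t)}$. The third is at most
$\|\beta\|_{1}\|\nabla u\|_{\infty}$, which is bounded by Lemma \ref{bounds}.
Discarding the non-negative term $\alpha_{+}\|\partial u\|_{2}^{2}$, we get
$$\alpha_{-}\|\db u\|_{2}^{2}\leq n\|u\|_{2}^{2}
+Ce^{kt}\sqrt{\delta(t)}\;t^{-n}.$$
The hypotheses imply that $k\geq2$ and
$(k-1)\alpha_{-}\geq(e^{2n}-1)/2\geq2n$. So by \eqref{gap} the left hand side is
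at least $2n\big(\|u\|_{2}^{2}-\|\Pi u\|_{2}^{2}\big)$, and hence
$$\|\Pi u\|_{2}^{2}\geq\tfrac12\|u\|_{2}^{2}-Ce^{kt}\sqrt{\delta(t)}\;t^{-n}.$$
The eigenfunction expansion of $u$ shows that $\|u\|_{2}^{2}=Q_{k}(2t)$ and
$\|\Pi u\|_{2}^{2}=e^{-2nkt}\rho_{k,X}(x)\leq\rho_{k,X}(x)$, which completes the
proof.
\end{proof}

\subsubsection{The topological obstruction}

For a given $k$ the term $Q_{k}(2t)$ may be very small. For example, if $X$ is
close to an orbifold and $x$ is near a point whose isotropy group acts
non-trivially on the fibre of $L^{k}$, then the contributions to the heat kernel
from different holonomies cancel. This is the obstruction met in
\cite[Section 3.2.2]{DS}. We deal with it by averaging over $k$.

\begin{prop}\label{power}
There are $\gamma,\Lambda>0$, depending only on $n$ and $v$, such that for every
$t\in(0,1/2]$ there is an integer $k$ with
$$n\leq kt\leq\Lambda,\qquad Q_{k}(2t)\geq\gamma\,t^{-n}.$$
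\end{prop}

\begin{proof}
Let $\pi:P\to X$ be the unit circle bundle of $L$, with connection form
$i\theta$, so that $d\theta=-\pi^{*}\omega$. For $0<\tau\leq1/2$ give $P$ the
metric $\pi^{*}g+\tau^{-1}\theta^{2}$. The fibres are geodesics of length
$2\pi/\sqrt\tau$. By O'Neill's formulae \cite[Chapter 9]{Besse}, the Ricci
tensor of $P$ is $\Ric-g/(2\tau)$ on horizontal vectors and $n/(2\tau)$ on unit
vertical vectors, and it has no mixed terms because $\omega$ is parallel. So the
Ricci curvature of $P$ is at least $-1/\tau$, and \eqref{diag} applies to $P$ at
time $\tau$, with $m=2n+1$.

The Fourier components of a function on $P$ are sections of the bundles $L^{k}$,
for $k\in{\mathbb Z}$, and on these the Laplacian of $P$ acts as
$\Delta-k^{2}\tau$. Hence, for $z\in\pi^{-1}(x)$, the heat kernel of $P$
satisfies
$$H^{P}_{\tau}(z,z)=\frac{\sqrt\tau}{2\pi}\sum_{k\in{\mathbb Z}}
e^{-k^{2}\tau^{2}}Q_{k}(\tau).$$
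Put $a_{k}=\tau^{n}Q_{k}(\tau)$, so that $0\leq a_{k}=a_{-k}\leq A$. Then
\eqref{diag} says that
\begin{equation}\label{average}
\tau\sum_{k\in{\mathbb Z}}e^{-k^{2}\tau^{2}}a_{k}\geq c_{0},
\end{equation}
for a constant $c_{0}\in(0,1]$ depending only on $n$.

Now set $\eta=c_{0}/(10A)$ and take $\tau=\eta t/n\leq\eta$. The terms with
$|k|\tau<\eta$ contribute at most $A(2\eta+\tau)\leq3A\eta$ to the left hand
side of \eqref{average}. Since $e^{-r^{2}}\leq\eta e^{-r}$ for $r\geq1/\eta$,
the terms with $|k|\tau>1/\eta$ contribute at most
$A\eta\,\tau\sum_{k\neq0}e^{-|k|\tau}\leq2A\eta$. So the remaining terms
contribute at least $c_{0}/2$. As
$\tau\sum_{k\neq0}e^{-k^{2}\tau^{2}}\leq\sqrt\pi<2$, there is an integer $k$
with
$$\eta\leq k\tau\leq1/\eta,\qquad a_{k}\geq c_{0}/4\geq\eta .$$
The first condition says that $n\leq kt\leq\Lambda$, where $\Lambda=n/\eta^{2}$.

To pass from time $\tau$ to time $2t$, write
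$\tau=(1-q)\frac\tau2+q\cdot2t$ with $q=\eta/(4n-\eta)\in(0,1)$. Convexity of
$\log Q_{k}$ gives
$$\eta\leq\tau^{n}Q_{k}(\tau)
\leq\big(\tau^{n}Q_{k}(\tau/2)\big)^{1-q}\big(\tau^{n}Q_{k}(2t)\big)^{q}
\leq2^{n}A\,\big(t^{n}Q_{k}(2t)\big)^{q}.$$
So we can take $\gamma=(2^{-n}\eta/A)^{1/q}$.
\end{proof}

\subsubsection{Completion of the proof}

Define
\begin{equation}\label{constants}
\delta_{0}=\Big(\frac{\gamma}{4C_{2}e^{\Lambda}}\Big)^{2},\qquad
t_{0}=\tfrac12\,e^{-C_{1}/\delta_{0}} .
\end{equation}
These depend only on $n$ and $v$. Since
$\int_{t_{0}}^{1/2}dt/t=C_{1}/\delta_{0}$, Lemma \ref{entropy} provides a time
$t\in[t_{0},1/2]$ with $\delta(t)\leq\delta_{0}$. For this $t$ choose $k$ by
Proposition \ref{power}. Then $1\leq k\leq\Lambda/t_{0}$, and Proposition
\ref{peak} gives
$$\rho_{k,X}(x)\geq\Big(\frac\gamma2-C_{2}e^{\Lambda}\sqrt{\delta_{0}}\Big)t^{-n}
=\frac{\gamma}{4}\,t^{-n}\geq\frac\gamma4 .$$
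This proves Theorem \ref{local}, with $k_{1}=\lfloor\Lambda/t_{0}\rfloor$ and
$b_{1}=\gamma/4$, and with it Theorem \ref{main}. \qed

\subsection{Further discussion}

The introduction to \cite{DS} raises the question whether computable constants
can be extracted from the proof, even in principle. No compactness argument has
been used above. Every constant is obtained by elementary operations from $n$,
$v$ and the explicit constants of the Li-Yau and Bishop-Gromov inequalities, so
$k_{0}$ and $b$ are computable. The values are far from realistic, because of
the exponentials in \eqref{constants} and the factorial in the definition of
$k_{0}$.

\end{document}
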